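\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\slr}{SL(2,\rr)}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\R}{{\mathcal R}}
\newcommand{\mf}{\mathfrak}
\newcommand{\preu}{\noindent{\sl Proof:~}}
\newcommand{\bull}{~\textsc{q.e.d.}\medskip}
\begin{document}
\title{Lattices as Linear Parts of Proper Affine Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $L$ be a connected linear semisimple Lie group without compact factors, and
let $\G$ be a lattice in $L$. A representation $\lambda$ of $\G$ on a finite
dimensional real vector space $V$ will be called {\it geometric} if
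$$
\lambda(\g)=\tau(\g,\sigma(\g)),
$$
where $\sigma$ is a homomorphism from $\G$ to a compact Lie group $C$, possibly
trivial, and $\tau$ is a continuous representation of $L\times C$ on $V$. An
affine action is {\it geometric} when its linear part is. Recall that $L$ is an
almost direct product of connected normal subgroups $L_i$ such that
$\G_i=\G\cap L_i$ is an irreducible lattice in $L_i$, and that the product of
the $\G_i$ has finite index in $\G$ \cite[Chapter V]{Rag}. We call the $\G_i$
the {\it irreducible factors} of $\G$.

We determine the lattices which have a proper action of this kind.

\begin{theorem}\label{main}
The lattice $\G$ has a proper geometric affine action if and only if each of its
irreducible factors is a non-uniform lattice in a group locally isomorphic to
$\slr$.
\end{theorem}

\begin{coro}\label{cor}
Let $\Delta$ be a properly discontinuous group of affine transformations of $V$.
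If the linear part of $\Delta$ is a lattice in a connected semisimple subgroup of
$GL(V)$ without compact factors, then this lattice is virtually a product of free
groups.
\end{coro}

For $\slr$ the answer is classical. G.~Margulis found proper actions of free
groups on $\rr^3$ \cite{Mar83}, and T.~Drumm showed that every torsion free
non-uniform lattice of $SO_0(2,1)$ is the linear part of such an action
\cite{Drumm}. Uniform lattices were excluded by G.~Mess in dimension 3
\cite{Mess} (see also \cite{GM}), and by F.~Labourie for all irreducible
representations \cite{Lab}. The latter result has been extended to Hitchin linear
parts \cite{DZ,Lab22}. For irreducible lattices of higher rank, Margulis'
superrigidity provides a fixed point.

The work is therefore in the other groups of real rank one, where to our knowledge
the question had not been settled. Both ingredients of a proper action can be
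present there. For instance, if $\G$ is the group of a cusped hyperbolic
3-manifold, then $H^1(\G,\mf{sl}(2,\cc))\neq0$, and suitable Schottky groups
\cite{Smi16} and quasi-Fuchsian groups \cite{BCS} do act properly on
$\mf{sl}(2,\cc)$. Our theorem says that Drumm's construction nevertheless has no
analogue for hyperbolic manifolds of dimension at least 3, nor for Picard modular
groups, whatever the representation of $L$. The hypothesis on the linear part is
needed: by \cite{DGK}, many lattices of $SO(n,1)$ act properly with other linear
parts. We say nothing about those.

We write the Margulis invariant as an integral along the geodesic flow and show
that its Liouville average is zero, so that it cannot have a sign. This scheme is
due to Labourie for closed surfaces \cite{Lab}. The link between properness and
the convex set of averages of the invariant comes from Goldman, Labourie and
Margulis \cite{GLM}, and has been developed for Anosov groups in \cite{GT,Gho}.
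Vector valued invariants, and the role played by the compact centralizer of a
split torus, appear in the work of I.~Smilga \cite{Smi16,Smi22}. We prove here
the forms of these arguments that we need.

The main difficulty lies in the cusps. For uniform lattices, Raghunathan's
vanishing theorem \cite{Rag65} leaves few representations with first cohomology.
In the non-uniform case there are more classes, and their Margulis invariants may
grow exponentially in a cusp and fail to be integrable, as they do in Drumm's
examples. We show that, outside $\slr$, the leading term of this growth has mean
zero under the rotations of the cusp. So either it changes sign, or it is absent
and the average can be taken.

\section{The Margulis cocycle}

Until Section \ref{other}, $L$ is simple of real rank one, and
$\rho(\g)x=\lambda(\g)x+u(\g)$ is a geometric affine action of $\G$ on $V$. In
this section we attach to $\rho$ a function on a homogeneous space whose ergodic
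integrals control properness.

\subsection{Notations}

Properness is not affected by passing to a subgroup of finite index. We may thus
assume that $\G$ is neat \cite[Theorem 6.11]{Rag}: no eigenvalue of an element of
$\G$ is a root of unity other than 1. In particular $\G$ is torsion free. We also
replace $C$ by the closure of $\sigma(\G)$. We regard $\G$ as a lattice in
$G=L\times C$ through $\g\mapsto(\g,\sigma(\g))$, we write $gv$ for $\tau(g)v$,
and we put $Y=\G\backslash G$.

Let $L=NAK$ be an Iwasawa decomposition, with $A=\{a_t=\exp(tX)\}$. Let $M$ be
the centralizer of $A$ in $K$, let $\hat M=M\times C$, and let $\bar N$ be the
horospherical group opposite to $N$. We choose the sign of $X$ so that, for a
norm on the Lie algebra of $G$ and some $c>0$,
$$
|{\rm Ad}(a_{-t})W|\leq e^{-ct}|W|,\qquad |{\rm Ad}(a_{t})Z|\leq e^{-ct}|Z|
\qquad(W\in\mf n,\ Z\in\bar{\mf n},\ t\geq0).
$$
This norm defines a left invariant metric on $G$, hence a metric on $Y$. Elements
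of the Lie algebra act on functions as left invariant vector fields.

Since $\G L$ is dense in $G$, the group $L$ acts ergodically on $Y$. By the
Howe--Moore theorem \cite{HM}, the flow $y\mapsto ya_t$ is mixing for the Haar
measure.

Write $V=V_-\oplus V_0\oplus V_+$ according to the sign of the eigenvalues of
$X$, with projections $\pi_-,\pi_0,\pi_+$. These commute with $\hat MA$, and
$\pi_0a_t=\pi_0$. We give $V_0$ an $\hat M$-invariant scalar product.

\subsection{A function on $Y$}

A partition of unity on $\G\backslash L/K$ gives a smooth map $s:L/K\to V$ with
$s(\g x)=\rho(\g)s(x)$. We view $s$ as a function on $G$, right invariant under
$K\times C$. For $Z\in\mf l$, the functions
$$
\omega(Z)(g)=g^{-1}(Zs)(g),\qquad f=\pi_0\,\omega(X)
$$
are defined on $Y$, and $f(ym)=m^{-1}f(y)$ for $m\in\hat M$. If $y=\G g$, then
\begin{equation}\label{integral}
\int_0^Tf(ya_t)\,dt=\pi_0\,g^{-1}\big(s(ga_T)-s(g)\big).
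\end{equation}
A {\it segment} is a piece of orbit $\{ya_t,\ 0\leq t\leq T\}$. For a continuous
function $h$ from $Y$ to a Euclidean space, let $\R(h)$ be the set of all limits
$$
\lim_{j\to\infty}\frac1{T_j}\int_0^{T_j}h(y_ja_t)\,dt ,
$$
where $T_j\to\infty$ and the segments lie in a common compact subset of $Y$. We
have $\R(\f\circ h)=\f(\R(h))$ for a linear map $\f$. Adding to $h$ the
derivative $XF$ of a smooth function on $Y$ does not change $\R(h)$.

Two choices of $s$ differ by $g\mapsto gv(g)$, for a function $v$ on $Y$, and
then the two functions $f$ differ by $X(\pi_0v)$. Hence $\R(f)$ depends only on
$\rho$. It is an $\hat M$-invariant subset of $V_0$.

\begin{proposition}\label{bounded}
Suppose that some $y\in Y$ has a relatively compact forward orbit, and that
$\int_0^Tf(ya_t)\,dt$ is bounded for $T\geq0$. Then $\rho$ is not proper.
\end{proposition}

\preu Let $y=\G g$ and $\omega_t=\omega(X)(ya_t)$, a bounded function of
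$t\geq0$. We have $s(ga_T)=s(g)+g\int_0^Ta_t\omega_t\,dt$. Put
$$
x=s(g)+g\int_0^\infty a_t\pi_-\omega_t\,dt .
$$
Then $(ga_T)^{-1}(x-s(ga_T))$ is equal to
$$
\int_T^\infty a_{t-T}\pi_-\omega_t\,dt-\int_0^Ta_{t-T}\pi_+\omega_t\,dt
-\int_0^Tf(ya_t)\,dt ,
$$
which is bounded. Write $ga_T=\g_Tk_T$, with $\g_T\in\G$ and $k_T$ in a compact
subset of $G$. The elements $\g_T$ go to infinity, while
$$
\rho(\g_T)^{-1}x=s(k_T)+k_T(ga_T)^{-1}\big(x-s(ga_T)\big)
$$
stays bounded.\bull

\section{A necessary condition for properness}

The aim of this section is the following statement.

\begin{proposition}\label{positive}
If $\rho$ is proper, there is an $\hat M$-invariant linear form $\f$ on $V_0$
which is nonnegative on $\R(f)$ and not identically zero on it.
\end{proposition}

\subsection{Gluing segments}

\begin{lemma}\label{connect}
Let $Y_0\subset Y$ be compact and $\e>0$. There is $T_0\geq1$ such that, for all
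$y,y'\in Y_0$, one can find $Z\in\bar{\mf n}$, $H\in\hat{\mf m}\oplus\mf a$ and
$W\in\mf n$, of norm at most $\e$, with
$$
y\exp(Z)a_{T_0}=y'\exp(H)\exp(W).
$$
\end{lemma}

\preu Cover $Y_0$ by finitely many small balls. By mixing, for $T_0$ large the
image of each ball meets all of them. So $yga_{T_0}=y'g'$, with $g$ and $g'$ as
close to $1$ as we wish, uniformly in $y$ and $y'$. Write $g=\exp(Z_1)p$, with
$Z_1\in\bar{\mf n}$ and $p\in\hat MAN$ both small. The element
$g'a_{-T_0}p^{-1}a_{T_0}$ is still close to $1$, so we may write it as
$\exp(H)\exp(W)\exp(Z_2)$ with small factors and $Z_2\in\bar{\mf n}$. It remains
to take $\exp(Z)=\exp(Z_1)\exp(-{\rm Ad}(a_{T_0})Z_2)$.\bull

Let $E$ be a Euclidean space with an orthogonal action of $\hat M$, and let
$h:Y\to E$ be smooth, with $h(ym)=m^{-1}h(y)$.

\begin{lemma}\label{glue}
Let $Y_0\subset Y$ be compact and $\e>0$. There is $T_0\geq1$ with the following
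property. Let ${\mathcal S}$ be a family of segments with endpoints in $Y_0$, all
contained in a compact set $Y_1$. Starting from $S_0=0$ and $t_0=0$, one can
construct vectors $S_i\in E$ and times $t_i$ as follows. At step $i$, knowing
$S_i$, we choose any segment of ${\mathcal S}$. If its length is $T_i$ and the
integral of $h$ along it is $d_i$, then
$$
t_{i+1}=t_i+T_0+T_i,\qquad |S_{i+1}-S_i-d_i|\leq\e|d_i|+B .
$$
Moreover, there is $x\in Y$ with relatively compact forward orbit such that, for
all $i$,
$$
\Big|\int_0^{t_i}h(xa_t)\,dt-S_i\Big|\leq B .
$$
The constant $B$ depends only on $h$, $Y_0$, $\e$, and on upper bounds for $|h|$
and $|dh|$ on the $1$-neighbourhood of $Y_1$.
\end{lemma}

\preu Let $Y_0'$ be the closed $1$-neighbourhood of $Y_0$. Apply Lemma
\ref{connect} to $Y_0'$ and to a small number $\e'$. We require that the elements
of $\hat M$ within $\e'$ of the identity move each $v\in E$ by at most $\e|v|$,
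and that $\e'(2+\sum_{j\geq0}e^{-cj})<1$.

Take any $x_0\in Y_0$. Suppose that $x_i$ has been constructed, with
$x_ia_{t_i}\in Y_0'$, and put $S_i=\int_0^{t_i}h(x_ia_t)\,dt$. Let $y_i$ be the
origin of the segment chosen at step $i$. Write
$$
x_ia_{t_i}\exp(Z_i)a_{T_0}=y_i\exp(H_i)\exp(W_i),
$$
and set $x_{i+1}=x_ia_{t_i}\exp(Z_i)a_{-t_i}$. Then
\begin{eqnarray*}
x_{i+1}a_t&=&x_ia_t\exp({\rm Ad}(a_{t_i-t})Z_i)\qquad(0\leq t\leq t_i),\\
x_{i+1}a_{t_i+T_0+r}&=&y_ia_r\exp(H_i)\exp({\rm Ad}(a_{-r})W_i)
\qquad(0\leq r\leq T_i).
\end{eqnarray*}
The second line shows that $x_{i+1}a_{t_{i+1}}\in Y_0'$. The first shows that the
$x_i$ converge to a point $x$, and that for $j\geq i$ and $t\leq t_i$ the
distance from $x_ja_t$ to $x_ia_t$ is $O(e^{-c(t_i-t)})$. By the choice of $\e'$,
all these pieces of orbits stay in the union of the $1$-neighbourhood of $Y_1$
and a compact set depending only on $Y_0$ and $T_0$. The estimate for $x$
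follows.

Finally, $S_{i+1}-S_i$ is the sum of three terms. The change of the integral on
$[0,t_i]$ is bounded, and so is the integral on $[t_i,t_i+T_0]$. Up to a bounded
error, the integral on the last interval is $m_i^{-1}d_i$, where $m_i$ is the
$\hat M$-component of $\exp(H_i)$.\bull

\subsection{Proof of Proposition \ref{positive}}

Assume that no such form exists. We shall produce an orbit as in Proposition
\ref{bounded}. Let $E$ be the span of $\R(f)$, and write $f=f_1+f_2$ according to
the $\hat M$-invariant decomposition $V_0=E\oplus E^\perp$.

First, {\it the integrals of $f_2$ are bounded along any relatively compact
forward orbit}. Indeed, let $Y_0=Y_1$ be a compact set containing the orbit, and
apply Lemma \ref{glue} to $f_2$, with $\e=1/4$. Suppose that a segment of the
orbit has integral $d$ with $|d|>4B$. Choosing this segment at every step, we get
$|S_i|\geq i|d|/2$, while $t_i$ is proportional to $i$. This gives a nonzero
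element of $\R(f_2)$, against the definition of $E$.

Next, a linear form which is nonnegative on $\R(f)$ vanishes on $\R(f)$, since
otherwise its average over $\hat M$ would be a form as in the statement. Suppose
that $E\neq0$. By compactness of the unit sphere of $E$, there are
$r_1,\dots,r_k\in\R(f)$ and $\delta>0$ such that each unit vector $e\in E$
satisfies $\langle e,r_j\rangle\leq-\delta$ for some $j$. Let $R=\max|r_j|$, so
that $R\geq\delta$.

All the $r_j$ are limits of averages along segments lying in one compact set
$Y_0$. Apply Lemma \ref{glue} to $f_1$, with $Y_1=Y_0$ and $\e=\delta/(8R)$. For
each $j$, fix a segment in $Y_0$, of length $\ell_j\geq8B/\delta$, on which the
average of $f_1$ is within $\delta/8$ of $r_j$. At step $i$, choose $j$ with
$\langle S_i,r_j\rangle\leq-\delta|S_i|$ and use the $j$-th segment. We obtain
$$
S_{i+1}-S_i=\ell_j(r_j+e_i),\qquad |e_i|\leq\delta/2 .
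$$
The increments are thus bounded, and
$\langle S_i,S_{i+1}-S_i\rangle\leq-\ell_j\delta|S_i|/2$. Hence $|S_{i+1}|<|S_i|$
as soon as $|S_i|$ is large, and the sequence $S_i$ is bounded. Since
$t_{i+1}-t_i$ is bounded too, we have found a relatively compact forward orbit
along which the integrals of $f_1$ are bounded. When $E=0$, any relatively
compact forward orbit will do, and Lemma \ref{glue} provides one.

In both cases the integrals of $f$ are bounded along this orbit, so $\rho$ is not
proper.\bull

\subsection{Removing the compact factor}\label{remove}

Let $\f$ be an $\hat M$-invariant form on $V_0$, and extend it to $V$ as
$\f\circ\pi_0$. It is invariant under $MA\times C$, so it factors through the
$G$-equivariant projection from $V$ onto the space $V^C$ of $C$-invariant
vectors. The action $\rho$ descends to an affine action on $V^C$. The function
$$
h=\f\circ f
$$
is the one attached to this new action, and it is defined on $\G\backslash L$. As
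$C$ is compact, $\R(h)$ is the same on $\G\backslash G$ and on $\G\backslash L$.
{\it In the study of $h$ we may therefore assume that $C$ is trivial.} We do so
in the next two sections. Note that $h$ is right invariant under $M$.

\section{Cusps}\label{cusps}

In this section $\G$ is non-uniform, $L$ is not locally isomorphic to $\slr$, and
$\R(h)\subset[0,+\infty)$. We show that $h$ can be corrected in the cusps so as
to become bounded.

\subsection{The Margulis invariant of a loxodromic element}

Let $\infty$ and $0$ be the attracting and repelling points of $a_1$ on the
boundary of $L/K$. We identify the complement of $\infty$ with $N$, by
$n\mapsto n\cdot0$. The element $a_t$ then acts by the dilation
$\delta_t(n)=a_tna_{-t}$, and $M$ acts by conjugation. For $g\in L$, put
$g^-=g\cdot0$ and $g^+=g\cdot\infty$.

For distinct boundary points $p$ and $q$, let $\f_{p,q}=\f\circ g^{-1}$, where
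$g$ is any element with $(g^-,g^+)=(p,q)$. This linear form on $V$ is well
defined because $\f$ is $MA$-invariant. It depends smoothly on $(p,q)$, and
$$
\f_{gp,gq}=\f_{p,q}\circ g^{-1},\qquad h(g)=\f_{g^-,g^+}\big((Xs)(g)\big).
$$
Let $\g\in\G$ be loxodromic, with repelling point $p$ and attracting point $q$.
Its {\it Margulis invariant}
$$
\alpha(\g)=\f_{p,q}(\rho(\g)x-x)
$$
does not depend on $x\in V$. Write $\g=gma_\ell g^{-1}$, with $m\in M$ and
$\ell>0$. By (\ref{integral}), $\alpha(\g)=\int_0^\ell h(ga_t)\,dt$. The orbit of
$\G g$ is relatively compact and $h$ is $\ell$-periodic along it. Hence
$\alpha(\g)/\ell\in\R(h)$, and
\begin{equation}\label{alpha}
\alpha(\g)\geq0 .
\end{equation}

\subsection{Cocycles on the horospherical group}

Let ${\mathcal Z}$ be the space of continuous cocycles $\eta:N\to V$, that is, of
maps with $\eta(nn')=\eta(n)+n\eta(n')$. Differentiation identifies it with
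$Z^1(\mf n,V)$. The group $MA$ acts on ${\mathcal Z}$ by
$(g\eta)(n)=g\,\eta(g^{-1}ng)$. The next lemma is the only place where $\slr$ has
to be excluded.

\begin{lemma}\label{kostant}
Every $M$-invariant element of ${\mathcal Z}$ has the form $n\mapsto nx-x$.
\end{lemma}

\preu It is enough to show that $H^1(\mf n,U)$ has no nonzero $\mf m$-invariant
vector, for every irreducible complex representation $U$ of $\mf l$. Let $\mf t$
be a Cartan subalgebra of $\mf m$. Choose positive roots for
$(\mf t\oplus\mf a)_\cc$ which include the roots of $\mf n$, and let $\mu$ be the
highest weight of $U$.

By Kostant's theorem \cite{Kos}, $H^1(\mf n,U)$ is the sum of the irreducible
$(\mf m\oplus\mf a)$-modules of highest weights
$$
\mu-(k+1)\beta,\qquad k=2\langle\mu,\beta\rangle/|\beta|^2,
$$
where $\beta$ runs over the simple roots which do not vanish on $\mf a$. If one
of these modules has an $\mf m$-invariant vector, then $\mu-(k+1)\beta$ vanishes
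on $\mf t$.

Let $\bar\beta$ be the conjugate root, equal to $\beta$ on $\mf a$ and to
$-\beta$ on $\mf t$. It is positive and has the same length as $\beta$. Since
$\beta-\bar\beta$ vanishes on $\mf a$, it is orthogonal to $\mu-(k+1)\beta$, and
so
$$
(k+1)\langle\beta,\beta-\bar\beta\rangle=\langle\mu,\beta-\bar\beta\rangle
\leq\langle\mu,\beta\rangle=\frac k2|\beta|^2 .
$$
If $\bar\beta\neq\beta$, then $\langle\beta,\bar\beta\rangle\leq|\beta|^2/2$, and
the left side is at least $(k+1)|\beta|^2/2$. Therefore $\bar\beta=\beta$, and
$\beta$ vanishes on $\mf t$.

As $\beta$ is simple, its root vector is a lowest weight vector for $\mf m$.
Having weight zero, it is $\mf m$-invariant. Thus $\mf m$ has a nonzero invariant
vector in the root space of the simple restricted root. But for
$\mf l\neq\mf{sl}(2,\rr)$ this space has dimension at least 2, and the identity
component of $M$ is transitive on its unit sphere. This is a contradiction.\bull

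\subsection{A section adapted to the cusps}\label{adapted}

Write $g=n(g)a_{t(g)}k(g)$ for the Iwasawa decomposition, and call $t(g)$ the
{\it height} of $g$. By \cite{GR}, $Y$ is the union of a compact set and finitely
many disjoint cusps. We describe one of them. After conjugating $\G$ and $\rho$
by an element of $L$, it is the quotient of $\{t\geq0\}$ by $\G\cap MN$, and
$\G_N=\G\cap N$ is cocompact in $N$ and of finite index in $\G\cap MN$. By
neatness, $\G\cap MN=\G_N$.

The affine maps $\rho(\g)$, for $\g\in\G_N$, are unipotent. By Malcev's theorem
\cite[Theorem 2.11]{Rag}, the restriction of $\rho$ to $\G_N$ extends to an
affine action of $N$ with linear part $\tau$, which we still write $\rho$. A
point $x_0\in V$ gives a cocycle
$$
\eta(n)=\rho(n)x_0-x_0 .
$$
By Lemma \ref{kostant}, the average of $\eta$ over $M$ is $n\mapsto nx-x$ for
some $x$. Replacing $x_0$ by $x_0-x$, we arrange that
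\begin{equation}\label{average}
\int_Mm\eta\,dm=0 .
\end{equation}
We now choose $s$ so that, in each cusp,
$$
s(g)=\rho(n(g))x_0=x_0+\eta(n(g))\qquad\hbox{for }t(g)\geq1 .
$$
This is possible by a partition of unity, and it does not change $\R(h)$.

A family $(\Psi_\zeta)_{\zeta\in{\mathcal Z}}$ of smooth vector valued functions
on $L$ will be called {\it covariant} if it is linear in $\zeta$ and satisfies
$$
\Psi_\zeta(ng)=\Psi_\zeta(g),\qquad\Psi_{m\zeta}(mg)=\Psi_\zeta(g)
\qquad(n\in N,\ m\in M).
$$
For $Z\in\mf l$, the family $g\mapsto g^{-1}Z(\zeta\circ n)(g)$ is covariant. Its
value at $\zeta=\eta$ is $\omega(Z)$ in the region $t>1$. The product of a
covariant family and a left $MN$-invariant scalar function is covariant.

\begin{lemma}\label{covariant}
If $(\Psi_\zeta)$ is covariant, the integral of $\Psi_\eta$ over any slab
$\{t_1\leq t\leq t_2\}$ of the cusp is zero.
\end{lemma}

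\preu The Haar measure has the form $e^{-c't}\,dn\,dt\,dk$, so it suffices to
show that $\int_K\Psi_\eta(a_tk)\,dk=0$ for all $t$. The linear map
$\zeta\mapsto\int_K\Psi_\zeta(a_tk)\,dk$ is $M$-invariant, because
$\Psi_{m\zeta}(a_tk)=\Psi_\zeta(a_tm^{-1}k)$. It vanishes on $\eta$ by
(\ref{average}).\bull

\subsection{The invariant of an excursion}

For $\zeta\in{\mathcal Z}$ and distinct $p,q\in N$, put
$$
b_\zeta(p,q)=\f_{p,q}\big(\zeta(q)-\zeta(p)\big).
$$
This smooth function depends only on $p^{-1}q$, and we also write it
$b_\zeta(p^{-1}q)$. For $g\in MA$ we have $b_{g\zeta}(gqg^{-1})=b_\zeta(q)$.

Decompose $\eta=\sum_\nu\eta_\nu$, where $a_t\eta_\nu=e^{-\nu t}\eta_\nu$. Each
$\eta_\nu$ satisfies (\ref{average}), since $M$ commutes with $A$. Writing
$b=b_\eta$ and $b_\nu=b_{\eta_\nu}$, we obtain
\begin{equation}\label{homog}
b=\sum_\nu b_\nu,\qquad b_\nu(\delta_tq)=e^{\nu t}b_\nu(q),\qquad
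\int_Mb_\nu(m^{-1}qm)\,dm=0 .
\end{equation}

\begin{proposition}\label{tame}
For $\nu>0$, the function $b_\nu$ is zero.
\end{proposition}

\preu Suppose not, and let $\nu>0$ be the largest exponent with $b_\nu\neq0$. By
the last identity of (\ref{homog}), there is $q_0\neq1$ in $N$ with
$b_\nu(q_0)<0$. Since $\G_N$ is cocompact in $N$, we can find $t_j\to+\infty$ and
$n_j\in\G_N$ with $\delta_{-t_j}(n_j)\to q_0$.

Fix $\g_0\in\G$ with $\g_0\infty\neq\infty$, and let $\g_j=n_j\g_0$. On the
boundary, $\g_j$ converges to $\infty$ locally uniformly away from
$\g_0^{-1}\infty$, and $\g_j^{-1}$ converges to $\g_0^{-1}\infty$ locally
uniformly away from $\infty$. For large $j$, the element $\g_j$ is therefore
loxodromic, and its repelling and attracting points $p_j$ and $q_j$ satisfy
$$
p_j\to\g_0^{-1}\infty,\qquad q_j\to\infty,\qquad n_j^{-1}p_j\to\infty,\qquad
q_j':=n_j^{-1}q_j=\g_0q_j\to\g_0\infty .
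$$
In particular $p_j$ and $q'_j$ are bounded in $N$. Computing $\alpha(\g_j)$ at
the point $x_0$, we find that $\alpha(\g_j)-b(p_j,q_j)$ is equal to
$$
\f_{p_j,q_j}\big(\rho(p_j)x_0-x_0\big)+
\f_{n_j^{-1}p_j,\,q'_j}\big(\rho(\g_0)x_0-\rho(q'_j)x_0\big).
$$
Both linear forms converge and both vectors are bounded, so this difference is
bounded. On the other hand,
$\delta_{-t_j}(p_j^{-1}q_j)=\delta_{-t_j}(p_j^{-1}n_jq'_j)$ tends to $q_0$. By
(\ref{homog}),
$$
e^{-\nu t_j}\alpha(\g_j)\longrightarrow b_\nu(q_0)<0 ,
$$
which contradicts (\ref{alpha}).\bull

\subsection{A bounded representative}

\begin{proposition}\label{correct}
There is a smooth $M$-invariant function $F$ on $Y$ such that $h'=h-XF$ is
bounded and has bounded differential. In each cusp, $F$ coincides for $t\geq3$
with the value at $\eta$ of a covariant family.
\end{proposition}

\preu We work in one cusp. For $\zeta\in{\mathcal Z}$, define
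$$
F^\pm_\zeta(g)=\f_{g^-,g^+}\big(\zeta(n(g))-\zeta(g^\pm)\big)
\qquad\hbox{when }g^\pm\neq\infty .
$$
The points $g^\pm$ are constant along the flow. Hence $XF_\eta^\pm=h$ in the
region $t>1$, and $F^-_\eta-F^+_\eta=b(g^-,g^+)$.

The sets $\{k^-=\infty\}$ and $\{k^+=\infty\}$ are disjoint compact subsets of
$K$, invariant under $M$ on both sides. Choose a smooth $M$-bi-invariant function
$\theta$ on $K$, equal to $0$ near the first set and to $1$ near the second, and
extend it by $\theta(g)=\theta(k(g))$. Then
$$
F_\zeta=\theta F^-_\zeta+(1-\theta)F^+_\zeta
$$
is a covariant family of smooth functions on $L$, right invariant under $M$. Let
$F$ be the product of $F_\eta$ and a smooth function of the height which is $0$
for $t\leq2$ and $1$ for $t\geq3$. We do this in every cusp, and put $F=0$
elsewhere.

For $t>3$ we have $h'=-(X\theta)\,b(g^-,g^+)$. The function $X\theta$ depends
only on $k(g)$, and vanishes near the two sets above. By (\ref{homog}) and
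Proposition \ref{tame},
$$
h'(na_tk)=\sum_{\nu\leq0}e^{\nu t}\psi_\nu(k),
$$
where the $\psi_\nu$ are smooth functions on $K$. The left invariant derivatives
of $t(g)$ and of $\psi_\nu(k(g))$ depend only on $k(g)$, so they are bounded.
Thus $h'$ and $dh'$ are bounded in the cusps, and the rest of $Y$ is relatively
compact.\bull

\section{Main theorem in rank one}

We now prove the following.

\begin{theorem}\label{rankone}
Let $L$ be simple of real rank one. Suppose that $\G$ is uniform, or that $L$ is
not locally isomorphic to $\slr$. Then no geometric affine action of $\G$ is
proper.
\end{theorem}

Assume that $\rho$ is proper. By Proposition \ref{positive} and paragraph
\ref{remove}, we obtain a function $h=\f\circ f$ on $Y=\G\backslash L$ such that
\begin{equation}\label{contra}
\R(h)\subset[0,+\infty),\qquad\R(h)\neq\{0\}.
\end{equation}
If $\G$ is uniform, put $h'=h$ and $\chi=1$. Otherwise, take $s$ as in paragraph
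\ref{adapted} and $h'$ as in Proposition \ref{correct}. In that case, let
$\chi:Y\to[0,1]$ be smooth and compactly supported, equal to $1$ outside the
regions $t\geq4$ of the cusps, and a function of the height inside them. In both
cases $\R(h')=\R(h)$.

We claim that
\begin{equation}\label{zero}
\int_Yh'=0 .
\end{equation}
For $Z,W\in\mf l$, differentiating the relation $(Ws)(g)=g\,\omega(W)(g)$ gives
$$
Z(\omega(W))-W(\omega(Z))+d\tau(Z)\omega(W)-d\tau(W)\omega(Z)=\omega([Z,W]).
$$
Put $\kappa(Z)=\int_Y\chi\,\omega(Z)$. We multiply the identity by $\chi$ and
integrate by parts:
$$
d\tau(Z)\kappa(W)-d\tau(W)\kappa(Z)-\kappa([Z,W])
=\int_Y\big((Z\chi)\,\omega(W)-(W\chi)\,\omega(Z)\big).
$$
The right side is zero. This is clear if $\chi=1$. Otherwise the integrand is
supported in slabs of the cusps, where it comes from a covariant family, and
Lemma \ref{covariant} applies.

Thus $\kappa$ is a cocycle of the semisimple Lie algebra $\mf l$. By Whitehead's
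lemma, $\kappa(Z)=d\tau(Z)v$ for some $v\in V$. Therefore
$$
\int_Y\chi h=\f\big(\pi_0\,d\tau(X)v\big)=0 .
$$
This proves (\ref{zero}) in the uniform case. In the other case, Lemma
\ref{covariant} also gives
$$
\int_Y\chi\,XF=-\int_Y(X\chi)F=0,
$$
so that $\int_Y\chi h'=0$. Since $h'$ is bounded, we may let $\chi$ increase to
$1$, and (\ref{zero}) follows.

The next lemma, applied to $h'$, now contradicts (\ref{contra}). It is a finite
volume version of the lemma on Anosov flows used in \cite{Lab}.

\begin{lemma}
Let $\psi$ be a smooth $M$-invariant function on $\G\backslash L$, bounded and
with bounded differential. If $\R(\psi)$ is contained in $[0,+\infty)$ and
contains a positive number, then $\int\psi>0$.
\end{lemma}

\preu A positive element of $\R(\psi)$ is a limit of averages along segments
lying in the interior of some compact set $Y_0$. Apply Lemma \ref{glue} to
$\psi$, with $\e=1/2$. As $\psi$ and $d\psi$ are bounded on all of $Y$, one
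constant $B$ works for every $Y_1$.

Every segment with endpoints in $Y_0$ has integral at least $-2B$. Indeed, by
repeating a segment with integral $d<-2B$, we would get $S_i\leq i(d/2+B)$, hence
a negative element of $\R(\psi)$.

On the other hand, some segment with endpoints in the interior of $Y_0$ has
integral greater than $2B+1$. Call $T$ its length. By continuity there is a
nonempty open set ${\mathcal O}$ such that every segment of length $T$ starting
in ${\mathcal O}$ has these two properties.

By the ergodic theorem, for almost every $y$ the times at which $ya_t$ lies in
${\mathcal O}$ have positive density. Among them we can select
$t_1<t_2<\dots$, with $t_{j+1}\geq t_j+T$ and $t_j=O(j)$. The integral of
$\psi(ya_t)$ exceeds $2B+1$ on $[t_j,t_j+T]$, and is at least $-2B$ on
$[t_j+T,t_{j+1}]$. Hence it is at least $j$ on $[t_1,t_{j+1}]$. The ergodic
averages of $\psi$ thus have a positive limit, and this limit is the mean of
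$\psi$.\bull

This completes the proof of Theorem \ref{rankone}.

\section{Other groups}\label{other}

We return to a general semisimple group $L$, and finish the proofs of the
statements of the introduction.

Suppose that $\G$ has a proper geometric affine action. Its restriction to each
irreducible factor $\G_i$ is again proper and geometric. If $L_i$ has real rank
at least 2, a theorem of Margulis \cite[Theorem IX.6.15]{Mar91} states that
$H^1(\G_i,V)=0$ for every finite dimensional real representation $V$. The
infinite group $\G_i$ would then fix a point, which is impossible. So $L_i$ has
rank one and is simple. By Theorem \ref{rankone}, it is locally isomorphic to
$\slr$ and $\G_i$ is non-uniform.

Conversely, suppose that all the factors are of this type. Let $\G_i'$ be a
torsion free subgroup of finite index in $\G_i$. The adjoint representation
identifies it with a finitely generated free discrete subgroup of $SO_0(2,1)$. By
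Drumm's theorem \cite{Drumm}, such a group is the linear part of a proper affine
action on $\rr^3=\mf l_i$. Hence $\G'=\prod\G_i'$, which has finite index in
$\G$, has a proper affine action $\rho'$ on $\mf l$ with linear part ${\rm Ad}$.

The group $\G$ acts by right translations on the affine space of maps
$w:\G\to\mf l$ such that $w(\g'\g)=\rho'(\g')w(\g)$ for all $\g'\in\G'$.
Evaluation at the identity is $\G'$-equivariant, so $\G'$ acts properly on this
space, and therefore $\G$ does. The linear part is
${\rm Ad}\otimes\rr[\G'\backslash\G]$, which is geometric, with $C$ finite. This
proves Theorem \ref{main}.

Last, let $\Delta$ be as in Corollary \ref{cor}, with linear part $\G\subset L$.
The translations in $\Delta$ form a lattice in a subspace $W$ of $V$. This
subspace is invariant under $\G$, hence under $L$ by the Borel density theorem.
Since the translations are cocompact in $W$, the induced action of $\G$ on $V/W$
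is proper, and it is geometric. By Theorem \ref{main}, the irreducible factors of
$\G$ are virtually free, and the corollary follows.

\end{document}
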